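\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thmm}{Theorem}
\renewcommand{\thethmm}{\Alph{thmm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\cA{{\mathcal A}}
\def\cU{{\mathcal U}}
\def\cR{{\mathcal R}}
\def\bP{{\mathbf P}}
\def\bF{{\mathbf F}}
\def\gs{{\mathfrak g}}
\def\e{\epsilon}
\def\ka{\kappa}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\GL}{GL}

\title[Local limit theorems via product boxes]
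{Local limit theorems for quasimorphisms, translation lengths and random matrix products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove local limit theorems under a finite second moment for three classes of functions of a random walk on a group: homogeneous quasimorphisms of countable groups, translation lengths on Gromov hyperbolic spaces, and the norm, coefficients and spectral radius of strongly irreducible proximal products of real matrices. The first two results require no regularity of a boundary cocycle. The third replaces the exponential moment in Le Page's local limit theorem by a second moment in every dimension. The proofs use boxes analogous to those of Margulis' flow box method, in the nonuniform version used by W.~Wu for volume asymptotics in nonpositive curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

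Let $S_n$ be a sum of $n$ independent copies of a real random variable with mean $\lambda$ and variance $\sigma^2\in(0,\infty)$, whose law is not carried by a translate of a lattice. The local limit theorem of Stone \cite{St} says that for every $f\in C_c(\RR)$,
\begin{equation}\label{e:stone}
\lim_{n\to\infty}\sup_{z\in\RR}\left|\sigma\sqrt n\,\EE f(S_n-z)-\gs\Big(\frac{z-n\lambda}{\sigma\sqrt n}\Big)\int_\RR f(s)\,ds\right|=0,
\end{equation}
where $\gs$ is the standard Gaussian density. The lattice version is due to Gnedenko. Thus the moment condition which gives the central limit theorem (CLT for short) already determines the law of $S_n$ in windows of bounded size.

For a product $w_n=g_1\cdots g_n$ of independent random matrices, Le Page \cite{LP} proved the analogue of \eqref{e:stone} for $\log\|w_nv\|$ in 1982, assuming an exponential moment. See \cite{BQ3} for extensions and \cite{GQX} for matrix coefficients. The main tool is the spectral gap of a transfer operator on H\"older functions, which is where the exponential moment is used. Benoist and Quint \cite{BQ1} proved the CLT under a second moment by martingale methods, and Aoun \cite{Ao} deduced it for the spectral radius. For $\mathrm{SL}_2(\mathbb C)$, Dinh, Kaufmann and H.~Wu \cite{DKW} found a spectral gap on a Sobolev type space. They obtained the local limit theorem for $\log\|w_nv\|$ under a second moment, and for coefficients under a third moment. As far as we know, the second moment case has remained open in higher dimensions.

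A parallel problem concerns functions which are additive only up to a bounded error. The CLT for special quasimorphisms is due to Horsham and Sharp \cite{HS} and to Calegari and Fujiwara \cite{CF}. Bj\"orklund and Hartnick \cite{BH} proved it for all square integrable quasimorphisms along random walks, and their result was recently extended beyond locally compact groups in \cite{Da}. For actions on hyperbolic spaces the CLT was obtained in \cite{BQ2,Ho,MS,Ch1}. In this setting the local limit theorems known to us, such as the counting theorems in \cite{Sa,Ca}, concern functions with additional arithmetic structure or H\"older regularity. A general quasimorphism, or the Busemann cocycle of a general hyperbolic space, has neither. The difficulty is present even for finitely supported walks, since the error in additivity has the same order as the window.

\subsection{Statement of main results}
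In this paper we treat both problems by one method. Let $\mu$ be a probability measure on a group $G$, and let $w_n=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$. Let $\ka:G\to\RR$ be a \emph{class function}, that is, $\ka(gg')=\ka(g'g)$ for all $g,g'\in G$.

\begin{definition}\label{llt}
We call $\ka$ \emph{asymptotically lattice} if there are $h>0$ and $b\in\RR$ such that
$$\dist(\ka(w_n),nb+h\ZZ)\to0\quad\text{in probability}.$$
In this case we take the largest such $h$, and let $m_n$ be $h$ times the counting measure on $nb+h\ZZ$. Otherwise $m_n$ is the Lebesgue measure. We say that $\ka$ \emph{satisfies the local limit theorem} if there are $\lambda\in\RR$ and $\sigma>0$ such that for every $f\in C_c(\RR)$,
\begin{equation}\label{e:llt}
\lim_{n\to\infty}\sup_{z\in\RR}\left|\sigma\sqrt n\,\EE f(\ka(w_n)-z)-\gs\Big(\frac{z-n\lambda}{\sigma\sqrt n}\Big)\int f(s-z)\,dm_n(s)\right|=0.
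\end{equation}
\end{definition}

In all cases below a largest $h$ exists, by Proposition \ref{lattice}. Recall that $\varphi:G\to\RR$ is a \emph{homogeneous quasimorphism} if $\varphi(gg')-\varphi(g)-\varphi(g')$ is bounded on $G\times G$ and $\varphi(g^k)=k\varphi(g)$ for all $k\in\ZZ$.

\begin{thmm}\label{quasi}
Let $G$ be a countable group, $\varphi$ a homogeneous quasimorphism, and $\mu$ a probability measure on $G$ with $\int\varphi^2d\mu<\infty$. Suppose that $\varphi$ is not constant on $\supp\mu^{*k}$ for some $k$. Then $\varphi$ satisfies the local limit theorem.
\end{thmm}

\begin{remark}
The lattice alternative cannot be read off from the set of values of $\varphi$. Take a countable non-elementary subgroup of $\mathrm{PSL}_2(\RR)$ containing an elliptic element of infinite order. Let $G$ be its preimage in the universal cover, $\varphi$ the translation number, and $\mu$ fully supported. The values of $\varphi$ generate a dense subgroup of $\RR$. But $w_n$ is hyperbolic with probability tending to one, and then $\varphi(w_n)\in\ZZ$.
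\end{remark}

Next let $G$ act by isometries on a Gromov hyperbolic space $X$ with base point $o$. The \emph{translation length} of $g\in G$ is $\tau(g):=\lim_k d(o,g^ko)/k$. The measure $\mu$ is \emph{non-elementary} if the semigroup generated by its support contains two loxodromic elements with disjoint pairs of fixed points.

\begin{thmm}\label{hyp}
Let a countable group $G$ act by isometries on a separable geodesic Gromov hyperbolic space $X$. Let $\mu$ be non-elementary with $\int d(o,go)^2d\mu(g)<\infty$, and suppose that $\tau$ is not constant on $\supp\mu^{*k}$ for some $k$. Then $\tau$ satisfies the local limit theorem.
\end{thmm}

Neither the space nor the action is assumed to be proper. So Theorem \ref{hyp} applies to mapping class groups acting on curve graphs, as well as to all word metrics on non-elementary hyperbolic groups.

A probability measure on $\GL_d(\RR)$ is \emph{strongly irreducible} if its support preserves no finite union of nonzero proper subspaces. It is \emph{proximal} if the closed semigroup generated by its support contains a matrix with a unique eigenvalue of maximal modulus, which is simple. Such a measure has a unique stationary probability measure $\nu$ on the projective space $\mathrm P(\RR^d)$. We write $\|\cdot\|$ for the Euclidean operator norm and $\rho$ for the spectral radius.

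\begin{thmm}\label{matrix}
Let $d\ge2$, and let $\mu$ be a strongly irreducible and proximal Borel probability measure on $\GL_d(\RR)$ with
$$\int\big(\log\max\{\|g\|,\|g^{-1}\|\}\big)^2d\mu(g)<\infty.$$
Let $Z_n$ be either $\log\rho(w_n)$, or $\log\|M_1w_nM_2\|$ for fixed nonzero $d\times d$ matrices $M_1,M_2$. Then there are $\lambda\in\RR$ and $\sigma>0$, depending only on $\mu$, such that for all $v\in \mathrm P(\RR^d)$, $\Psi\in C(\mathrm P(\RR^d))$ and $f\in C_c(\RR)$,
$$\sigma\sqrt n\,\EE\big[\Psi(w_nv)f(Z_n-z)\big]-\gs\Big(\frac{z-n\lambda}{\sigma\sqrt n}\Big)\int\Psi\,d\nu\int_\RR f(s)\,ds\to0$$
as $n\to\infty$, uniformly in $z\in\RR$.
\end{thmm}

Taking each $M_i$ to be the identity or of rank one gives the operator norm, the norm cocycle and the matrix coefficients. Moments enter the proofs of all three theorems only through the CLT.

Our scheme of proof has parallels with Margulis' approach to counting \cite{Ma}, in the form developed for rank one spaces by Ricks \cite{Ri} and W.~Wu \cite{Wu}. Three ideas from \cite{Wu} have analogues here. The sharp calculation is done only in local product boxes, where the Busemann cocycle is almost constant \cite[Section 2.4]{Wu}. A long element joining two boxes maps one into the other \cite[Section 3]{Wu}. Finally, a set of directions on which the estimates are not uniform contributes at most a constant times its measure times the expected order of growth \cite[Section 4.5]{Wu}, so no rate of convergence is needed.

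Two new ingredients are required for random walks. First, the Shadow Lemma is replaced by a uniform concentration bound of order $n^{-1/2}$, which we prove by induction on scales (Proposition \ref{upper}). Secondly, in Theorems \ref{quasi} and \ref{hyp} there is no continuity to provide boxes. We build them from one place where the defect of additivity is almost maximal and another where it is almost minimal. Cutting a cyclic word at places of the first kind bounds $\ka$ from above, cutting it at places of the second kind bounds $\ka$ from below, and the two bounds almost agree (Lemma \ref{sandwich}). The use of almost extremal configurations is inspired by Bradley's work on $\psi$-mixing \cite{Br}.

This construction applies to class functions, and it leaves open the following.

\begin{question}
In the setting of Theorem \ref{hyp}, what is the asymptotic law of the displacement $d(o,w_no)$ in windows of bounded size?
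\end{question}

\section{Probabilistic toolbox}
Throughout, $G$ is a countable group or $\GL_d(\RR)$, and $\ka$ is a Borel class function.

\subsection{Random words}
A \emph{word} of length $n$ is an element of $G^n$, and a \emph{random word} has the product law $\mu^n$. A function on $G$ is evaluated on a word by multiplying its letters. We also write $w_n$ for the random word $(g_1,\dots,g_n)$. Both $\mu^n$ and $\ka$ are invariant under cyclic rotation of words. This allows us to prescribe a few letters at almost no cost.

\begin{lemma}\label{rotate}
Divide $w_n$ into consecutive blocks, each of length at least $Jr$. Let $\Phi$ be a bounded function of the first $r$ letters of each block. Then there is a function $\Phi_J$ of the first $Jr$ letters of each block such that
$$\EE|\Phi_J-\EE\Phi|\le \|\Phi\|_\infty J^{-1/2}\quad\text{and}\quad \EE[\Phi f(\ka(w_n))]=\EE[\Phi_Jf(\ka(w_n))]$$
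for every bounded Borel function $f$.
\end{lemma}
\begin{proof}
Let $\Phi_J$ be the average of the rotations of $\Phi$ by $0,r,\dots,(J-1)r$ places. These depend on disjoint sets of letters, so $\Phi_J$ has variance at most $\|\Phi\|_\infty^2/J$. The identity follows from rotation invariance.
\end{proof}

Let $\eta=\eta_1\eta_2\cdots$ and $\xi=\cdots\xi_2\xi_1$ be independent infinite random words. We write $\eta_{[k]}$ for the first $k$ letters of $\eta$, and $\xi_{[j]}$ for the last $j$ letters of $\xi$. Then
\begin{equation}\label{e:model}
\tilde w_n:=\eta_{[\lceil n/2\rceil]}\,\xi_{[\lfloor n/2\rfloor]}
\end{equation}
is a random word of length $n$ both of whose ends stabilize as $n\to\infty$.

\subsection{Concentration function}
For a real random variable $Y$ with characteristic function $\chi$, put
$$Q(Y,L):=\sup_{z\in\RR}\PP(|Y-z|\le L).$$
There is an absolute constant $C_0$ such that for all $L>0$,
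\begin{equation}\label{e:esseen}
C_0^{-1}L\int_{|t|\le1/L}|\chi(t)|^2dt\le Q(Y,L)\le C_0L\int_{|t|\le1/L}|\chi(t)|\,dt.
\end{equation}
The upper bound is Esseen's inequality \cite{Es}. For the lower bound, let $Y'$ be an independent copy of $Y$ and $V=(Y-Y')/L$. Then
$$L\int(1-L|t|/2)_+|\chi(t)|^2dt=2\,\EE\frac{\sin^2V}{V^2},$$
and the right hand side is at most a constant times $Q(Y,L)$.

For a function $f$ on $\RR$ let $\|f\|_*:=\sum_{j\in\ZZ}\sup_{[j,j+1]}|f|$. Clearly
$$\EE|f(Y-z)|\le \|f\|_*\,Q(Y,1).$$

\subsection{A criterion}
We consider three conditions on $(\ka,\mu)$.

\medskip
\noindent\textbf{(H1)} \emph{Central limit theorem.} There are $\lambda\in\RR$ and $\sigma>0$ such that $(\ka(w_n)-n\lambda)/(\sigma\sqrt n)$ converges in law to a standard Gaussian variable.

\medskip
\noindent\textbf{(H2)} \emph{Local product boxes.} For every $\e>0$ there are $r\ge1$, a Borel set $\cA\subset G^r$ with $\mu^r(\cA)>0$, and Borel sets $\cU_n\subset G^n$ with $\mu^n(\cU_n)\ge1-\e$ for all large $n$, such that
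$$\Big|\ka(a_1u_1\cdots a_mu_m)-\sum_{i=1}^m\ka(a_iu_i)\Big|\le\e$$
whenever $m\in\{2,3\}$, $a_i\in\cA$ and $u_i\in\bigcup_n\cU_n$.

\medskip
\noindent\textbf{(H3)} \emph{Coarse additivity.} There is a function $c:G\to\RR$ with the following property. For every $\e>0$ there are $K$ and $k_0$ such that, for all $x\in G$ and independent random words $u_1,u_2,u_3$ of the same length $k\ge k_0$,
$$\Big|\ka(xu_1u_2u_3)-c(x)-\sum_{i=1}^3\ka(u_i)\Big|\le K$$
outside $E_1\cup E_2\cup E_3$, where $\PP(E_i)\le\e$ and the event $E_i$ is determined by the two words other than $u_i$.

\begin{theorem}\label{criterion}
If \textup{(H1)}, \textup{(H2)} and \textup{(H3)} hold, then $\ka$ satisfies the local limit theorem, with the constants $\lambda,\sigma$ of \textup{(H1)}.
\end{theorem}

\section{Using boxes and independence}
This section contains the proof of Theorem \ref{criterion}. We assume (H1)--(H3), and put $\chi_n(t):=\EE e^{it\ka(w_n)}$.

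\subsection{Asymptotic multiplicativity}
Given $\cA$ as in (H2), an \emph{$\cA$-word} of length $n$ is a random word of length $n$ conditioned on its first $r$ letters forming an element of $\cA$. It has the form $au$, where $a\in\cA$ and $u$ is an independent random word. Apply Lemma \ref{rotate} with one block, $\Phi=\mathbf 1_\cA/\mu^r(\cA)$ and $J=\lfloor n/r\rfloor$. We get
\begin{equation}\label{e:aword}
\sup_{t\in\RR}\big|\EE e^{it\ka(au)}-\chi_n(t)\big|\to0\quad\text{as }n\to\infty.
\end{equation}

\begin{lemma}\label{mult}
For every $T>0$ we have $\sup_{|t|\le T}|\chi_{n+k}(t)-\chi_n(t)\chi_k(t)|\to0$ as $\min\{n,k\}\to\infty$.
\end{lemma}
\begin{proof}
Fix $\e>0$, and let $a_1u_1$, $a_2u_2$ be independent $\cA$-words of lengths $n$ and $k$. By Lemma \ref{rotate} with two blocks,
$$\chi_{n+k}(t)=\EE e^{it\ka(a_1u_1a_2u_2)}+o(1)$$
uniformly in $t$. By (H2), the last expectation differs from $\EE e^{it\ka(a_1u_1)}\,\EE e^{it\ka(a_2u_2)}$ by at most $(T+4)\e$ for large $n,k$. Now use \eqref{e:aword} and let $\e\to0$.
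\end{proof}

\subsection{The lattice alternative}
Define $\cR:=\{t\in\RR:|\chi_n(t)|\to1\}$.

\begin{proposition}\label{lattice}
The set $\cR$ is a discrete subgroup of $\RR$. Moreover:
\begin{enumerate}
\item There is $b\in\RR$ such that $e^{it(\ka(w_n)-nb)}\to1$ in probability for every $t\in\cR$.
\item For all $A,T>0$,
$$\limsup_{n\to\infty}\ \sup\big\{|\chi_n(t)|:|t|\le T,\ \dist(t,\cR)\ge A/\sqrt n\big\}\le e^{-\sigma^2A^2/4}.$$
\end{enumerate}
In particular, $\ka$ is asymptotically lattice if and only if $\cR\ne\{0\}$. In that case $\cR=(2\pi/h)\ZZ$, where $h$ is the largest span in Definition \ref{llt}.
\end{proposition}
\begin{proof}
Fix $t$ and $T>|t|$. Choose $N$ such that the error in Lemma \ref{mult} is at most $1/10$ for $n,k\ge N$.

Suppose first that $|\chi_k(t)|<1/2$ for some $k\ge N$. The same inequality holds on a neighborhood $V\subset[-T,T]$ of $t$, so $|\chi_n|\le 3/5$ on $V$ for all $n\ge k+N$. Thus $s:=\limsup_n\sup_V|\chi_n|$ is less than $1$. Splitting $n$ into two halves gives $s\le s^2$, and hence $s=0$.

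Otherwise $s':=\liminf_n|\chi_n(t)|\ge1/2$. Since $|\chi_{2n}(t)|=|\chi_n(t)|^2+o(1)$, we have $s'\le s'^2$, and hence $t\in\cR$. So $\cR$ is closed, and $\chi_n\to0$ locally uniformly outside $\cR$.

Let $w_n'$ be an independent copy of $w_n$. Then $t\in\cR$ if and only if $e^{it(\ka(w_n)-\ka(w_n'))}\to1$ in probability, so $\cR$ is a group. If $\cR=\RR$, then $\ka(w_n)-\ka(w'_n)\to0$ in law, contradicting (H1). Therefore $\cR$ is discrete.

To prove (1) it suffices to consider a generator $t\neq0$ of $\cR$. For large $n$ put $\theta_n:=\chi_n(t)/|\chi_n(t)|$. By Lemma \ref{mult}, for all large $n,k$ we have
$$\theta_{n+k}=\theta_n\theta_ke^{i\omega(n,k)},$$
where $|\omega(n,k)|<1$ and $\omega(n,k)\to0$ as $\min\{n,k\}\to\infty$. Computing $\theta_{n+k+l}$ in two ways gives
$$\omega(n,k)+\omega(n+k,l)=\omega(k,l)+\omega(n,k+l).$$
Fix a Banach limit, and let $\omega_n$ be its value on the sequence $l\mapsto\omega(n,l)$. Then $\omega_n\to0$ and $\omega(n,k)+\omega_{n+k}=\omega_n+\omega_k$. So $n\mapsto\theta_ne^{i\omega_n}$ is multiplicative on the large integers, and therefore equals $e^{itnb}$ for some $b\in\RR$. Hence $e^{-itnb}\chi_n(t)\to1$, which proves (1). It follows that for $t_0\in\cR$,
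\begin{equation}\label{e:period}
\sup_{s\in\RR}\big|\chi_n(t_0+s)-e^{it_0nb}\chi_n(s)\big|\to0.
\end{equation}

To prove (2), take $t_n$ in the indicated set, and pass to a subsequence along which $t_n$ converges. If the limit is outside $\cR$, then $\chi_n(t_n)\to0$. Otherwise, by \eqref{e:period}, we may assume that $t_n\to0$ and $|t_n|\ge A/\sqrt n$. Put $k_n:=\lfloor A^2/(2t_n^2)\rfloor$. Then $k_n\to\infty$ and $k_n\le n/2$. By Lemma \ref{mult} and (H1),
$$|\chi_n(t_n)|\le|\chi_{k_n}(t_n)|+o(1)=e^{-\sigma^2A^2/4}+o(1).$$
The last assertion follows from (1), since any span $h$ as in Definition \ref{llt} satisfies $2\pi/h\in\cR$.
\end{proof}

\subsection{A uniform upper bound}

\begin{proposition}\label{upper}
There is $C>0$ such that $Q(\ka(xw_n),1)\le C/\sqrt n$ for all $x\in G$ and $n\ge1$.
\end{proposition}
\begin{proof}
Choose $\e>0$ with $(3+2C_0^2)\e\le1/2$, and take $K$ from (H3). Choose $L\ge\max\{K,1\}$ so large that $\dist(t,\cR)=|t|$ whenever $|t|\le1/L$, and choose $A$ with $e^{-\sigma^2A^2/4}<\e$. Put
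$$Q_k:=\sup_{x\in G}Q(\ka(xw_k),L).$$
Conditioning on the first letter shows that $Q_k$ is nonincreasing in $k$.

Write $w_{3k}=u_1u_2u_3$ with $k$ large. Since $\ka$ is a class function, $\ka(xu_1u_2u_3)=\ka(x'u_i)$, where $x'$ depends only on $x$ and the two words other than $u_i$. Conditioning on these two words, we get
$$\PP\big(E_i\cap\{|\ka(xw_{3k})-z|\le L\}\big)\le\e Q_k.$$
Therefore, by (H3) and \eqref{e:esseen},
$$Q_{3k}\le3\e Q_k+Q\Big(\sum_{i=1}^3\ka(u_i),2L\Big)\le3\e Q_k+2C_0L\int_{|t|\le1/L}|\chi_k(t)|^3dt.$$
By Proposition \ref{lattice}(2) and \eqref{e:esseen}, for large $k$ the last integral is at most
$$\frac{2A}{\sqrt k}+\e\int_{|t|\le1/L}|\chi_k(t)|^2dt\le\frac{2A}{\sqrt k}+\frac{\e C_0Q_k}{L}.$$
Thus $Q_{3k}\le\frac12Q_k+4C_0AL/\sqrt k$ for all large $k$. As $\sqrt3/2<1$, the sequence $\sqrt k\,Q_k$ is bounded along the powers of $3$. By monotonicity it is bounded.
\end{proof}

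Suppose that an integrable function $\Phi$ of $w_n$ does not depend on some block of $k$ consecutive letters. Conditioning on the other letters and rotating, we obtain
\begin{equation}\label{e:nonuniform}
\EE\big|\Phi\, f(\ka(w_n)-z)\big|\le \frac{C\|f\|_*}{\sqrt k}\,\EE|\Phi|.
\end{equation}
Here $z$ may also depend on the letters outside the block. This estimate controls all the exceptional sets below.

\begin{lemma}\label{decouple}
Divide $w_n$ into at most three consecutive blocks, each of length at least $n/4$. Let $\Phi$ be a fixed bounded function of the first $r$ letters of each block, and let $\|f\|_*<\infty$. Then, uniformly in $z$,
$$\EE[\Phi f(\ka(w_n)-z)]=\EE\Phi\cdot\EE f(\ka(w_n)-z)+o(n^{-1/2}).$$
The same holds for a fixed bounded function $\Phi$ of the first $r$ and the last $r$ letters of $w_n$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{rotate} with $J=\lfloor\sqrt n\rfloor$. For large $n$, the function $\Phi_J-\EE\Phi$ does not depend on a block of at least $n/5$ letters, and its $L^1$ norm tends to zero. So the first claim follows from \eqref{e:nonuniform}. The second reduces to the first by a rotation.
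\end{proof}

\subsection{Integration}

\begin{proof}[Proof of Theorem \ref{criterion}]
By Proposition \ref{upper}, both terms in \eqref{e:llt} are bounded by a constant times $\|f\|_*$, uniformly in $n$ and $z$. Every $f\in C_c(\RR)$ is a $\|\cdot\|_*$-limit of Schwartz functions whose Fourier transforms have compact support. So we may assume that $f$ is such a function, and that $\hat f(t)=\int f(s)e^{-its}ds$ vanishes outside $[-T,T]$, where $T\ge1$.

Fix $\e\in(0,1)$ and take $\cA$ and $\cU_n$ from (H2). Write $n=n_1+n_2+n_3$ with $|n_j-n/3|\le1$. Let $a_ju_j$ be independent $\cA$-words of lengths $n_j$, and put
$$Y_j:=\ka(a_ju_j),\qquad Y:=Y_1+Y_2+Y_3,\qquad Y':=\ka(a_1u_1a_2u_2a_3u_3).$$
By Lemma \ref{decouple},
$$\EE f(\ka(w_n)-z)=\EE f(Y'-z)+o(n^{-1/2}).$$
If all $u_j$ lie in $\bigcup_k\cU_k$, then
$$|f(Y'-z)-f(Y-z)|\le\e f_1(Y-z),\qquad f_1(s):=\sup_{|s'-s|\le1}|f'(s')|,$$
and $\|f_1\|_*<\infty$. For each $j$, the event $u_j\notin\bigcup_k\cU_k$ has probability at most $\e$ and does not involve the other two words. By Proposition \ref{upper}, applied to one of those words, its contribution to each of $\EE|f(Y'-z)|$ and $\EE|f(Y-z)|$ is $O(\e/\sqrt n)$. Also $Q(Y,1)\le Q(Y_j,1)\le 2C/\sqrt n$ for large $n$. Hence
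\begin{equation}\label{e:reduce}
\limsup_{n\to\infty}\ \sup_z\sqrt n\,\big|\EE f(\ka(w_n)-z)-\EE f(Y-z)\big|\le C_f\,\e,
\end{equation}
where $C_f$ does not depend on $\e$.

Let $\chi^{(j)}$ be the characteristic function of $Y_j$. By independence,
$$\sqrt n\,\EE f(Y-z)=\frac{\sqrt n}{2\pi}\int_{-T}^T\hat f(t)e^{-itz}\chi^{(1)}(t)\chi^{(2)}(t)\chi^{(3)}(t)\,dt.$$
Fix $A>0$. On the set where $\dist(t,\cR)\ge A/\sqrt n$, we have $|\chi^{(1)}|\le e^{-\sigma^2A^2/16}+o(1)$ by \eqref{e:aword} and Proposition \ref{lattice}(2). By \eqref{e:esseen},
$$\int_{-T}^T|\chi^{(j)}(t)|^2dt\le C_0T\,Q(Y_j,1)\le\frac{2CC_0T}{\sqrt n}.$$
By the Cauchy--Schwarz inequality, this set contributes $O(e^{-\sigma^2A^2/16})+o(1)$.

The remaining points have the form $t=t_0+s/\sqrt n$ with $|s|<A$, for finitely many $t_0\in\cR$. By \eqref{e:aword}, \eqref{e:period} and (H1), uniformly in $|s|<A$,
$$\prod_{j=1}^3\chi^{(j)}(t)=e^{it_0nb}\,e^{is\lambda\sqrt n-\sigma^2s^2/2}+o(1).$$
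Letting $n\to\infty$ and then $A\to\infty$, we obtain, uniformly in $z$,
\begin{align*}
\sqrt n\,\EE f(Y-z)
&=\sum_{t_0\in\cR}\hat f(t_0)e^{it_0(nb-z)}\cdot\frac1{2\pi}\int_\RR e^{-is\frac{z-n\lambda}{\sqrt n}-\frac{\sigma^2s^2}2}ds+o(1)\\
&=\frac1\sigma\,\gs\Big(\frac{z-n\lambda}{\sigma\sqrt n}\Big)\int f(s-z)\,dm_n(s)+o(1).
\end{align*}
When $\cR\ne\{0\}$, the last step is the Poisson summation formula. Combining this with \eqref{e:reduce} and letting $\e\to0$ gives \eqref{e:llt}.
\end{proof}

\section{Local product boxes without continuity}
In this section we obtain (H2) from coarse information, and prove Theorem \ref{quasi}. The group $G$ is countable, and all words have letters in $\supp\mu$. Thus for each finite word $g$, the maps $\eta\mapsto g\eta$ and $\xi\mapsto\xi g$ multiply the measure of every set by a positive constant.

Let $\ell:G\to\RR$ be a function such that, for each $g\in G$, both $\ell(gy)-\ell(y)$ and $\ell(yg)-\ell(y)$ are bounded in $y$, and the limit
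$$\ka(g)=\lim_{k\to\infty}\ell(g^k)/k$$
exists in $\RR$. Then $\ka$ is a class function. We write
$$\partial\ell(x,y):=\ell(xy)-\ell(x)-\ell(y).$$

\begin{definition}\label{coarse}
A \emph{coarse box} consists of a set $\bP$ of left infinite words and a set $\bF$ of right infinite words, both of positive measure, together with a set $\Sigma$ of nonempty finite words which is closed under concatenation, such that:
\begin{enumerate}
\item $\bP g\subset\bP$ and $g\bF\subset\bF$ for all $g\in\Sigma$;
\item there is $K$ such that for all $\xi\in\bP$, $\eta\in\bF$ and $g\in\Sigma$,
$$\limsup_{j,k\to\infty}|\partial\ell(\xi_{[j]},\eta_{[k]})|\le K,\qquad\limsup_{k\to\infty}|\partial\ell(g,\eta_{[k]})|\le K;$$
\item $\PP(\xi\in\bP,\ \eta\in\bF,\ \tilde w_n\notin\Sigma)\to0$, where $\tilde w_n$ is defined in \eqref{e:model}.
\end{enumerate}
\end{definition}

\begin{proposition}\label{box}
If a coarse box exists, then \textup{(H2)} holds.
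\end{proposition}

Fix a coarse box. Integrals over $\bP$ and $\bF$ are taken with respect to the conditional probability measures.

\subsection{An exact cocycle}
The next lemma is a local version of the harmonic representatives of \cite{BM,BH}. Exact measurable cocycles replace coarse ones in a similar way in \cite{BF}.

\begin{lemma}\label{exact}
There are a bounded measurable function $D$ on $\bP\times\bF$, with mean zero in each variable separately, and a function $\psi:\Sigma\to\RR$ with $\psi-\ell$ bounded, such that
\begin{equation}\label{e:alpha}
\alpha(g,\eta)=\psi(g)+\int_\bP D(\xi g,\eta)\,d\xi
\end{equation}
satisfies, for all $g,g'\in\Sigma$ and almost every $\eta\in\bF$,
\begin{equation}\label{e:cocycle}
\alpha(gg',\eta)=\alpha(g,g'\eta)+\alpha(g',\eta).
\end{equation}
\end{lemma}
\begin{proof}
Consider the following countably many arrays of functions on $\bP\times\bF$, indexed by $(j,k)\in\NN^2$:
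$$\partial\ell(\xi_{[j]},\eta_{[k]}),\qquad \ell(g\eta_{[k]})-\ell(\eta_{[k]}),\qquad \ell(\xi_{[j]}g)-\ell(\xi_{[j]})\qquad(g\in\Sigma).$$
Truncate the first array at $\pm(K+1)$. At each point, this does not change its entries with $j$ and $k$ both large. Now every array is uniformly bounded.

Average each array over the square $N\le j,k<2N$. These averages form a bounded sequence, indexed by $N$, in a suitably weighted Hilbert sum of copies of $L^2(\bP\times\bF)$. By weak compactness and Mazur's lemma, some convex combinations of tails of this sequence converge in norm. After passing to a subsequence, all their coordinates converge almost everywhere. Denote by $\Lim$ the limit along the resulting sequence of weighted averages on $\NN^2$. The weights escape to infinity in both indices and are asymptotically translation invariant. So for an array which is bounded when both indices are large, $\Lim$ is unchanged by a shift of indices.

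Let $D(\xi,\eta)$, $\alpha(g,\eta)$ and $\beta(\xi,g)$ be the values of $\Lim$ on the three arrays. Then $|D|\le K$ and $|\alpha(g,\eta)-\ell(g)|\le K$. Shift invariance gives \eqref{e:cocycle}, and also
\begin{equation}\label{e:gromov}
\beta(\xi,g)+D(\xi g,\eta)=D(\xi,g\eta)+\alpha(g,\eta)
\end{equation}
almost everywhere, since both sides equal $\Lim\big(\ell(\xi_{[j]}g\eta_{[k]})-\ell(\xi_{[j]})-\ell(\eta_{[k]})\big)$.

Put $D_2(\eta):=\int_\bP D(\xi,\eta)\,d\xi$ and $D_1(\xi):=\int_\bF(D(\xi,\eta)-D_2(\eta))\,d\eta$. Replace $D$, $\alpha$ and $\beta$ by
$$D-D_1-D_2,\qquad\alpha(g,\eta)+D_2(g\eta)-D_2(\eta),\qquad\beta(\xi,g)+D_1(\xi g)-D_1(\xi).$$
Both identities are preserved, $D$ has mean zero in each variable, and $|\alpha(g,\eta)-\ell(g)|\le3K$. Define $\psi(g):=\int_\bP\beta(\xi,g)\,d\xi$. Integrating \eqref{e:gromov} in $\xi$ gives \eqref{e:alpha}. Integrating \eqref{e:alpha} in $\eta$ gives $\psi(g)=\int_\bF\alpha(g,\eta)\,d\eta$, so $|\psi-\ell|\le3K$.
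\end{proof}

\subsection{Extremal defects}
Integrating \eqref{e:cocycle} over $\bF$, we obtain
\begin{equation}\label{e:defect}
\psi(gg')-\psi(g)-\psi(g')=\Delta(g,g'):=\int_\bP\int_\bF D(\xi g,g'\eta)\,d\eta\,d\xi.
\end{equation}
Let $D_+$ and $D_-$ be the essential supremum and infimum of $D$. Then $D_-\le\Delta\le D_+$ on all of $\Sigma\times\Sigma$.

\begin{lemma}\label{sandwich}
Let $c,v_1,\dots,v_m\in\Sigma$ satisfy
\begin{equation}\label{e:extremal}
\Delta(v_i,c)\ge D_+-\e,\qquad\Delta(c,v_i)\le D_-+\e
\end{equation}
for all $i$. Then $|\ka(cv_1\cdots cv_m)-\sum_i\ka(cv_i)|\le2m\e$.
\end{lemma}
\begin{proof}
Let $s_1,\dots,s_m\in\Sigma$. Apply \eqref{e:defect} repeatedly to $(s_1\cdots s_m)^k$, divide by $k$, and let $k\to\infty$. Since $\psi-\ell$ is bounded, this gives
$$\sum_i(\psi(s_i)+D_-)\le\ka(s_1\cdots s_m)\le\sum_i(\psi(s_i)+D_+).$$
Put $I_i:=\psi(c)+\psi(v_i)+D_++D_-$. The upper bound with $s_i=cv_i$ gives
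$$\ka(cv_1\cdots cv_m)\le\sum_i\big(\psi(c)+\psi(v_i)+\Delta(c,v_i)+D_+\big)\le\sum_iI_i+m\e.$$
The lower bound with $s_i=v_ic$ gives
$$\ka(v_1c\cdots v_mc)\ge\sum_i\big(\psi(c)+\psi(v_i)+\Delta(v_i,c)+D_-\big)\ge\sum_iI_i-m\e.$$
The two left hand sides are equal, because $\ka$ is a class function. The case $m=1$ of these bounds says that $|\ka(cv_i)-I_i|\le\e$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{box}]
Let $u$ be a random word of length $n$, independent of $(\xi,\eta)$. We use two facts. First, for a fixed word $s$ and a measurable set $E$,
\begin{equation}\label{e:mixing}
\PP((\xi,us\eta)\in E)\to\PP(E),\qquad\PP((\xi su,\eta)\in E)\to\PP(E)
\end{equation}
as $n\to\infty$. This is clear if $E$ depends on finitely many letters. The general case follows by approximation, as the laws involved have uniformly bounded densities. Secondly, for fixed words $p$ and $q$,
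\begin{equation}\label{e:sigma}
\limsup_{n\to\infty}\PP(qup\notin\Sigma)\le\PP(q\eta\notin\bF)+\PP(\xi p\notin\bP).
\end{equation}
This follows from Definition \ref{coarse}(3) by conditioning $\eta$ to begin with $q$ and $\xi$ to end with $p$.

Fix $\e>0$, and let $E_\pm\subset\bP\times\bF$ be the set where $|D-D_\pm|\le\e/2$. Both sets have positive measure. Let $0<\theta<1/10$. By the martingale convergence theorem, there are finite words $p_\pm,q_\pm$ such that
$$\PP((\xi p_+,q_+\eta)\notin E_+)<\theta,\qquad\PP((\xi p_-,q_-\eta)\notin E_-)<\theta.$$
In particular, each of the four events $q_\pm\eta\notin\bF$ and $\xi p_\pm\notin\bP$ has probability less than $\theta$.

We claim that there is a word $c\in\Sigma$ such that
\begin{equation}\label{e:c}
\PP((\xi p_+,c\eta)\notin E_+)<4\theta,\qquad\PP((\xi c,q_-\eta)\notin E_-)<4\theta.
\end{equation}
Take $c=q_+up_-$ with $u$ a long random word. By \eqref{e:mixing}, the mean over $u$ of each probability in \eqref{e:c} is less than $\theta$. So each inequality in \eqref{e:c} fails with probability at most $1/4$. By \eqref{e:sigma}, $\PP(c\notin\Sigma)<2\theta$. Hence some value of $u$ works, and we fix $c$.

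For a word $u$ put $v(u):=q_-up_+$. Let $\cU_n$ consist of the words $u$ of length $n$ such that $v(u)\in\Sigma$ and
$$\PP((\xi v(u),c\eta)\notin E_+)\le\sqrt\theta,\qquad\PP((\xi c,v(u)\eta)\notin E_-)\le\sqrt\theta.$$
By \eqref{e:mixing} and \eqref{e:c}, the means over $u$ of these two probabilities are less than $4\theta$ for large $n$. Together with \eqref{e:sigma} and Markov's inequality, this gives
$$\mu^n(\cU_n)\ge1-2\theta-8\sqrt\theta$$
for large $n$. If $u\in\cU_n$, then by \eqref{e:defect} both $D_+-\Delta(v(u),c)$ and $\Delta(c,v(u))-D_-$ are at most
$$\frac\e2+\frac{(D_+-D_-)\sqrt\theta}{\PP(\bP)\PP(\bF)}.$$
Choose $\theta$ so small that this number and $2\theta+8\sqrt\theta$ are at most $\e$. Then \eqref{e:extremal} holds for $v_i=v(u_i)$ whenever $u_i\in\bigcup_n\cU_n$.

Finally let $a:=p_+cq_-$ and $\cA:=\{a\}$. For every $m\ge 1$, the word $au_1\cdots au_m$ is a rotation of $cv(u_1)\cdots cv(u_m)$. So Lemma \ref{sandwich} gives (H2) with $6\e$ in place of $\e$.
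\end{proof}

\subsection{Quasimorphisms}

\begin{proof}[Proof of Theorem \ref{quasi}]
Take $\ell=\ka=\varphi$. Condition (H3) holds with $c=\varphi$ and empty exceptional events. The sets of all left infinite, all right infinite and all nonempty finite words form a coarse box. So (H2) holds by Proposition \ref{box}.

Condition (H1) is the theorem of Bj\"orklund and Hartnick \cite{BH}. We recall their martingale argument in our notation. Put $\lambda:=\int\psi\,d\mu$. If $g$ is a random letter, then $\xi g$ has the same law as $\xi$. So \eqref{e:alpha} gives $\int\alpha(g,\eta)\,d\mu(g)=\lambda$ for almost every $\eta$. Thus
$$X_j:=\alpha(\eta_j,\eta_{j+1}\eta_{j+2}\cdots)-\lambda$$
is a stationary ergodic sequence of square integrable reverse martingale differences. By \eqref{e:cocycle}, the sum $X_1+\dots+X_n$ differs from $\varphi(\eta_{[n]})-n\lambda$ by a uniformly bounded amount. The martingale CLT \cite{Bi} gives convergence to a Gaussian law with variance $\sigma^2=\EE X_1^2$.

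If $\sigma=0$, then $\varphi(g)-n\lambda$ is bounded over all $n$ and all $g\in\supp\mu^{*n}$. Applying this to the powers of $g$ gives $\varphi(g)=n\lambda$, contrary to the hypothesis. So (H1) holds, and Theorem \ref{criterion} applies.
\end{proof}

\section{Local uniform expansion in hyperbolic spaces}
We turn to Theorem \ref{hyp}. Put $\ell(g):=d(o,go)$, so that $\ka=\tau$. Let $(x|y)$ be the Gromov product at $o$, and let $\delta\ge0$ be a constant for which $X$ satisfies the four point condition. We write $\langle g,g'\rangle:=(g^{-1}o|g'o)$, so that
$$\partial\ell(g,g')=-2\langle g,g'\rangle.$$

\subsection{Boundary convergence}
We use three known results.
\begin{enumerate}
\item[(F1)] Almost surely $w_no$ converges to a point of $\partial X$, and the law $\nu$ of the limit has no atoms \cite[Theorem 1.1]{MT}. The same holds for the reflected walk, with limit law $\check\nu$.
\item[(F2)] Under the hypotheses of Theorem \ref{hyp}, $(\ell(w_n)-n\lambda)/\sqrt n$ converges in law to a nondegenerate centered Gaussian variable, for some $\lambda$ \cite{Ch1,Ch2}.
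\item[(F3)] If $\langle s_i,s_{i+1}\rangle\le K$ and $\ell(s_i)\ge2K+2\delta+1$ for all $i\in\ZZ/m\ZZ$, then
$$\Big|\tau(s_1\cdots s_m)-\sum_i\ell(s_i)\Big|\le2m(K+\delta).$$
This is the usual estimate for chains with small Gromov products, applied to a periodic chain; see \cite[Section 3]{Go}.
\end{enumerate}

Let $\zeta^+:=\lim_k\eta_{[k]}o$ and $\zeta^-:=\lim_j\xi_{[j]}^{-1}o$. These points are independent, with laws $\nu$ and $\check\nu$, so they are almost surely distinct. By (F1), $(w_no|w_{\lceil n/2\rceil}o)\to\infty$ almost surely, and similarly for the reflected walk. Hence
\begin{equation}\label{e:ends}
\tilde w_no\to\zeta^+,\qquad\tilde w_n^{-1}o\to\zeta^-\qquad\text{in probability}.
\end{equation}
In particular $\langle w_n,w_n\rangle$ is tight and $\ell(w_n)\to\infty$ in probability. By (F3) with $m=1$, the difference $\ell(w_n)-\tau(w_n)$ is tight. So (F2) gives (H1).

\begin{lemma}\label{hypcoarse}
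Condition \textup{(H3)} holds with $c=\ell$.
\end{lemma}
\begin{proof}
Let $w_n'$ be an independent copy of the walk. For every $y\in X$, hyperbolicity gives
$$\PP((y|w_no)>K)^2\le\PP((w_no|w_n'o)>K-\delta).$$
The two walks have distinct limits, so $\sup_n(w_no|w'_no)<\infty$ almost surely. Hence $\PP((y|w_no)>K)\to0$ as $K\to\infty$, uniformly in $y$ and $n$. The same holds with $w_n^{-1}$ in place of $w_n$.

Consider the conditions that each of
$$\langle x,u_1\rangle,\quad\langle xu_1,u_2\rangle,\quad\langle u_2,u_3\rangle,\quad\langle u_3,xu_1\rangle,\quad\langle u_i,u_i\rangle\ \ (i=1,2,3)$$
is at most $K$, and that $\ell(u_i)\ge4K+2\delta+1$ for each $i$. If first $K$ and then the length $k$ are large, the probabilities that these conditions fail add up to at most $\e$, uniformly in $x$. Each condition involves at most two of the words $u_i$, so the failures can be grouped into events $E_1,E_2,E_3$ as in (H3).

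When all the conditions hold, we have $|\ell(xu_1)-\ell(x)-\ell(u_1)|\le2K$. Applying (F3) to $(xu_1,u_2,u_3)$ and to each $u_i$, we get
$$\Big|\tau(xu_1u_2u_3)-\ell(x)-\sum_i\tau(u_i)\Big|\le14(K+\delta).\qedhere$$
\end{proof}

\subsection{Construction of a coarse box}
Choose distinct points in $\supp\nu$ and $\supp\check\nu$. They have open neighborhoods $U^+$ and $U^-$ in $X\cup\partial X$ such that the Gromov product is bounded on $U^+\times U^-$. Let $\Sigma$ be the set of nonempty words $g$ such that
$$gU^+\subset U^+,\qquad g^{-1}U^-\subset U^-,\qquad g^{-1}o\in U^-.$$
It is closed under concatenation. The following lemma plays the role of the expansion lemma in \cite[Section 3]{Wu}.

\begin{lemma}\label{expansion}
Let $s_n$ be words with $s_no\to z^+\in U^+\cap\partial X$ and $s_n^{-1}o\to z^-\in U^-\cap\partial X$. Then $s_n\in\Sigma$ for all large $n$.
\end{lemma}
\begin{proof}
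For large $n$ we have $s_n^{-1}o\in U^-$. For $y\in X$,
$$(s_ny|s_no)=\ell(s_n)-(y|s_n^{-1}o),$$
and the same holds up to a bounded error for $y\in\partial X$. So $(s_ny|s_no)\to\infty$, and hence $(s_ny|z^+)\to\infty$, uniformly in $y\in U^+$. Since $U^+$ is a neighborhood of $z^+$, we get $s_nU^+\subset U^+$ for large $n$. The other inclusion follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp}]
Let $\bF$ be the set of $\eta$ for which $\zeta^+$ exists and lies in $U^+\cap\partial X$. Define $\bP$ in the same way using $\zeta^-$ and $U^-$. Both sets have positive measure. Condition (1) of Definition \ref{coarse} follows from the definition of $\Sigma$. Condition (2) holds because the Gromov product is bounded on $U^+\times U^-$. Condition (3) follows from \eqref{e:ends} and Lemma \ref{expansion}, by passing to almost surely convergent subsequences.

So Proposition \ref{box} gives (H2). We have already checked (H1) and (H3), and Theorem \ref{criterion} applies.
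\end{proof}

\section{Products of random matrices}
We now prove Theorem \ref{matrix}. Here $G=\GL_d(\RR)$, $\ka=\log\rho$, and $\langle\cdot,\cdot\rangle$ is the Euclidean inner product.

\subsection{Approximation by matrices of rank one}
Let $\gamma(g)$ be the ratio of the second singular value of $g$ to the first. Choose measurably unit vectors $g^+,g^-$ such that
$$\big\|g/\|g\|-g^+(g^-)^{\mathsf T}\big\|=\gamma(g).$$
Their signs will not matter. We use the following known results.
\begin{enumerate}
\item[(M1)] Almost surely $\gamma(w_n)\to0$ and the line $\RR w_n^+$ converges. The limit has law $\nu$, which gives zero mass to every proper projective subspace \cite[Chapter III]{BL}. The same holds for the transposed measure, with a law $\nu^*$.
\item[(M2)] There is $\lambda$ such that $(\log\|w_n\|-n\lambda)/\sqrt n$ converges in law to a nondegenerate centered Gaussian variable \cite[Theorem 1.1]{BQ1}.
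\end{enumerate}
As in \eqref{e:ends}, (M1) implies that $(\RR w_n^+,\RR w_n^-)$ converges in law to $\nu\otimes\nu^*$. For each nonzero matrix $M$, this measure vanishes on the set $\{(x,y):\langle y,Mx\rangle=0\}$. By compactness of the unit sphere of matrices, independent random words $u,u'$ therefore satisfy
\begin{equation}\label{e:transverse}
\lim_{\delta\to0}\ \limsup\ \sup_{\|M\|=1}\PP\big(|\langle u^-,Mu'^+\rangle|<\delta\big)=0,
\end{equation}
where the upper limit is taken as both lengths tend to infinity. Taking $M=ee^{\mathsf T}$, we get the same bound for $|\langle u^\pm,e\rangle|$, uniformly over unit vectors $e$.

We also use an elementary observation. Suppose that each of a bounded number of matrices $N_i$ of norm one is within $\theta$ of $x_iy_i^{\mathsf T}$, where $x_i,y_i$ are unit vectors. Then
\begin{equation}\label{e:product}
\Big\|N_1\cdots N_m-\prod_{i<m}\langle y_i,x_{i+1}\rangle\,x_1y_m^{\mathsf T}\Big\|\le m\theta.
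\end{equation}
Since $\rho$ is uniformly continuous on bounded sets, it follows that
\begin{equation}\label{e:radius}
\rho(MN_1\cdots N_m)=|\langle y_m,Mx_1\rangle|\prod_{i<m}|\langle y_i,x_{i+1}\rangle|+o(1)
\end{equation}
as $\theta\to0$, uniformly in all the data with $\|M\|=1$.

\begin{lemma}\label{matrixH}
The function $\ka=\log\rho$ satisfies \textup{(H1)}--\textup{(H3)} and is not asymptotically lattice.
\end{lemma}
\begin{proof}
By \eqref{e:radius} and (M1), $\ka(w_n)-\log\|w_n\|$ converges in law to an almost surely finite variable. So (M2) gives (H1).

For (H3), take $c(x)=\log\|x\|$. Require that $\gamma(u_i)\le\theta$ for each $i$, and that the numbers
$$\|x\|^{-1}|\langle u_3^-,xu_1^+\rangle|,\quad|\langle u_1^-,u_2^+\rangle|,\quad|\langle u_2^-,u_3^+\rangle|,\quad|\langle u_i^-,u_i^+\rangle|\ \ (i=1,2,3)$$
are at least $\delta$. Each condition involves at most two words. By (M1) and \eqref{e:transverse}, we can choose $\delta$ so that, for any $\theta>0$ and all large lengths, the probabilities of failure add up to at most $\e$. If $\theta$ is small in terms of $\delta$, then \eqref{e:radius} gives the bound in (H3), with $K$ depending only on $\delta$.

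For (H2), choose $\delta$ so that $\PP(|\langle w_n^\pm,e\rangle|<\delta)\le\e/3$ for all unit vectors $e$ and all large $n$. Let $\theta>0$. By (M1) and compactness, there are $r$ and unit vectors $e,e'$ such that
$$\cA:=\big\{a\in G^r:\big\|a/\|a\|-ee'^{\mathsf T}\big\|\le\theta\big\}$$
has positive measure. Let $\cU_n$ consist of the words $u$ of length $n$ with $\gamma(u)\le\theta$, $|\langle e',u^+\rangle|\ge\delta$ and $|\langle u^-,e\rangle|\ge\delta$. Then $\mu^n(\cU_n)\ge1-\e$ for large $n$. By \eqref{e:radius}, for $1\le m\le3$,
$$\ka(a_1u_1\cdots a_mu_m)=\sum_{i=1}^m\log\big(\|a_i\|\,\|u_i\|\,|\langle e',u_i^+\rangle\langle u_i^-,e\rangle|\big)+o(1)$$
as $\theta\to0$. So (H2) holds for small $\theta$.

Finally, suppose that $0\ne t\in\cR$. Let $u,u'$ be independent random words of length $n$, and put $V_n:=\ka(uu')-\ka(u)-\ka(u')$. By Proposition \ref{lattice}(1), $e^{itV_n}\to1$ in probability. By \eqref{e:radius}, $V_n$ converges in law to
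$$\log\frac{|\langle y,x'\rangle\langle y',x\rangle|}{|\langle y,x\rangle\langle y',x'\rangle|},$$
where $x,x'$ have law $\nu$, $y,y'$ have law $\nu^*$, and all four are independent. Hence this variable almost surely lies in $(2\pi/t)\ZZ$. By Fubini's theorem we can fix $x',y,y'$, with $y$ and $y'$ not proportional, so that $|\langle y',x\rangle|/|\langle y,x\rangle|$ takes only countably many values for $\nu$-almost every $x$. Each level set of this function lies in a union of two hyperplanes. This contradicts (M1).
\end{proof}

\subsection{Summing over pairs of boxes}

\begin{proof}[Proof of Theorem \ref{matrix}]
By Lemma \ref{matrixH} and Theorem \ref{criterion}, $\ka$ satisfies \eqref{e:llt} with $m_n$ the Lebesgue measure.

We first extend the upper bound to $Z_n$. Invertible matrices are dense and $\rho$ is continuous. So by Fatou's lemma, applied to open windows, Proposition \ref{upper} holds for all matrices $x$ after enlarging $C$. The absolute value of a coefficient $\langle e,w_ke'\rangle$ equals $\rho(e'e^{\mathsf T}w_k)$, and the norm of a matrix is within a factor $d$ of its largest entry in absolute value. Consequently, if an event $E$ does not depend on some block of $k$ consecutive letters, then conditioning on the other letters gives
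\begin{equation}\label{e:Zupper}
\PP\big(E\cap\{|Z_n-z|\le T\}\big)\le C_T\,\PP(E)/\sqrt k.
\end{equation}
In particular we may assume that $f$ is Lipschitz. We represent $v$ by a unit vector.

Fix $\e\in(0,1)$. Write $w_n=pu_1u_2u_3q$, where $p$ and $q$ have a fixed length $r$, and the $u_i$ have lengths $n/3+O(r)$. We impose three conditions:
\begin{enumerate}
\item $\gamma\le\theta$ for each of the five blocks;
\item $|\langle s^-,s'^+\rangle|\ge\delta$ for any two consecutive blocks $s,s'$;
\item $|\langle q^-,p^+\rangle|$, $|\langle q^-,v\rangle|$, $\|M_1p^+\|$ and $\|M_2^{\mathsf T}q^-\|$ are at least $\delta$.
\end{enumerate}
Each inequality involves at most two blocks, so it does not depend on one of $u_1,u_2,u_3$. By (M1) and \eqref{e:transverse}, we can choose $\delta$ so that, for any $\theta>0$, the probabilities of failure add up to at most $\e$ when $r$ and then $n$ are large.

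Under these conditions, \eqref{e:product} shows that $w_n/\|w_n\|$ is within $O(\theta/\delta^4)$ of $\pm p^+(q^-)^{\mathsf T}$. So we can choose $\theta$ such that
$$|\Psi(w_nv)-\Psi(p^+)|\le\e,\qquad|Z_n-\ka(w_n)-R(p,q)|\le\e,$$
where $R=0$ if $Z_n=\ka(w_n)$, and otherwise
$$R(p,q):=\log\frac{\|M_1p^+\|\,\|M_2^{\mathsf T}q^-\|}{|\langle q^-,p^+\rangle|}.$$
We then fix $r$ large enough for the bound on the failures, and such that $|\EE\Psi(p^+)-\int\Psi\,d\nu|\le\e$.

The function $R$ is bounded on the set defined by (3). So there is a function $R'(p,q)$ with finitely many values which is within $\e$ of $R$ on that set. Apply \eqref{e:nonuniform} and \eqref{e:Zupper} to the exceptional events, and the Lipschitz property of $f$ together with \eqref{e:Zupper} elsewhere. For large $n$ we get
$$\EE\big[\Psi(w_nv)f(Z_n-z)\big]=\sum_{s}\EE\big[\Psi(p^+)\mathbf 1_{\{R'=s\}}f(\ka(w_n)+s-z)\big]+O(\e/\sqrt n),$$
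where $s$ runs over the values of $R'$. The implied constant does not depend on $\e$ or $z$.

Each function $\Psi(p^+)\mathbf 1_{\{R'=s\}}$ depends only on the first $r$ and the last $r$ letters. So Lemma \ref{decouple} and \eqref{e:llt} apply to each term. Shifting $z$ by $s$ changes the Gaussian factor by $o(1)$, uniformly in $z$. Summing over $s$, we obtain
$$\sigma\sqrt n\,\EE\big[\Psi(w_nv)f(Z_n-z)\big]=\gs\Big(\frac{z-n\lambda}{\sigma\sqrt n}\Big)\,\EE\Psi(p^+)\int_\RR f(s)\,ds+O(\e)+o(1)$$
uniformly in $z$. Letting $n\to\infty$ and then $\e\to0$ completes the proof.
\end{proof}

\end{document}
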